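\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Mall}{\mathbf{M}^{\mathrm{all}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ob}{\operatorname{ob}}

\begin{document}

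\title{Invariance of plurigenera over non-reduced bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D15, 14E30, 14J10, 32G05}
\keywords{Direct images, plurigenera, base change, minimal models, stable maps}

\begin{abstract}
Let $f:\X\to S$ be a smooth family of projective manifolds of general type over a base that need not be reduced. We prove that the sheaves $f_*K_{\X/S}^m$ are locally free and commute with arbitrary base change. The same holds if the fibers have good minimal models, and for all non-uniruled fibers after an ample twist. It follows that canonical models exist simultaneously over any base, and that the moduli space of polarized non-uniruled manifolds is quasi-projective with its full scheme structure.
\end{abstract}

\maketitle

\section{Introduction}
Let $f:\X\to S$ be a smooth family of projective manifolds. Curvature formulas for direct images, such as those in \cite{Be09,Sch12} and Naumann's formula for a Poincar\'e type twist \cite{Na20}, start from a vector bundle on $S$ whose fibers are spaces of sections on the fibers of $f$. For the powers of $K_{\X/S}$ this bundle is provided by Siu's invariance of plurigenera \cite{Siu98,Siu02}, as long as $S$ is reduced. But Kuranishi spaces and moduli spaces can be non-reduced everywhere \cite{Ca89}, and then constancy of the plurigenera does not imply local freeness. An obstructed infinitesimal deformation lies in no family over a disc, so there is no total space on which to use $L^2$ extension theorems or the minimal model program. We prove the invariance of plurigenera over arbitrary bases for manifolds of general type, and more generally for manifolds with a good minimal model. We also prove a twisted version for all non-uniruled manifolds. The main point is that the minimal models of a smooth fiber follow all of its infinitesimal deformations. There are two applications, one to canonical models in families and one to the quasi-projectivity of moduli schemes.

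\section{Geometric setup and statement of results}
We work over $\C$. An \emph{Artin ring} is a local Artin $\C$-algebra $A$ with residue field $\C$. A surjection $A\to\bar A$ is \emph{small} if its kernel has length one; we identify the kernel with $\C$. Throughout, $X$ is a connected projective manifold of dimension $n$ and $X_A$ is a flat deformation of $X$ over $A$, not necessarily projective. Line bundles on a fiber are written additively. A minimal model is \emph{good} if its canonical divisor is semiample. Our main result is the following.

\begin{theorem}\label{main}
Let $f:\X\to S$ be a smooth proper morphism of complex spaces, or of schemes of finite type, with $S$ not necessarily reduced. Let $\LL$ be a line bundle on $\X$. Let $X=f^{-1}(s)$ be a connected projective fiber and $L=\LL|_X$. Assume one of the following:
\begin{itemize}
\item[(a)] $\LL$ is trivial, $m\geq1$, and $X$ has a good minimal model;
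\item[(b)] $X$ is not uniruled, $L$ is nef, $m\geq 2$, and $mK_X+L$ is big.
\end{itemize}
Then, near $s$, the sheaf $f_*(K_{\X/S}^m\otimes\LL)$ is locally free and commutes with arbitrary base change.
\end{theorem}

Good minimal models exist for manifolds of general type \cite{BCHM10}, and whenever $\kappa(X)\geq\max(0,n-3)$ \cite{Lai11}. In particular, \emph{every pluricanonical form on a manifold of general type extends to every infinitesimal deformation}. The same is true for all projective threefolds. We do not prove the untwisted statement without the hypothesis in (a), which the abundance conjecture predicts for all non-uniruled $X$. Case (b) applies to every non-uniruled $X$ and every ample $L$, since $K_X$ is then pseudoeffective \cite{BDPP13}.

For projective families over a reduced base, the invariance of plurigenera is due to Siu; see also \cite{Ka99,Pa07}. Proofs by the minimal model program, again over a reduced base, are given in \cite{KM92,Kol21}. For $m=1$, part (a) is a theorem of Deligne \cite[Thm.~5.5]{De68}. Levine \cite{Le83} extended pluricanonical forms order by order when their divisors are smooth, and Cao and P\u{a}un \cite{CP20} developed this approach for singular divisors in families over a disc. If $K_X$ is nef and big, (a) follows for $m\ge2$ from the vanishing of $H^1(X,mK_X)$. In general this group is not zero, and we have to pass to a minimal model.

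\begin{definition}
Let $\phi:X\dashrightarrow Y$ be a birational map to a $\Q$-factorial terminal projective variety such that $\phi^{-1}$ contracts no divisor. Let $p:W\to X$, $q:W\to Y$ be a common resolution. We call $Y$ an \emph{adjoint model} of $X$ if there is a $\Q$-divisor $H$ on $X$ such that
\begin{equation}\label{adj}
H-K_X\text{ is ample},\qquad H_Y:=\phi_*H\text{ is ample},\qquad p^*H\geq q^*H_Y .
\end{equation}
\end{definition}

Let $j:Y^\circ\hookrightarrow Y$ be the largest open set on which $\phi^{-1}$ is an open immersion. Its complement has codimension at least two, and we also view $Y^\circ$ as an open subset of $X$. Given a line bundle $N_A$ on $X_A$ with restriction $N$ to $X$, we define a sheaf of $A$-modules on $Y$ by
$$
N_{Y,A}:=j_*(N_A|_{Y^\circ}).
$$
For $A=\C$ this is the divisorial sheaf $\Oh_Y(N_Y)$, where $N_Y=\phi_*N$. We say that $N_A$ \emph{descends} to $Y$ if $N_{Y,A}$ is flat over $A$ and $N_{Y,A}\otimes_AA'=N_{Y,A'}$ for every quotient $A'$ of $A$.

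\begin{theorem}\label{models}
Let $X$ be non-uniruled and let $Y$ be an adjoint model of $X$. Then every line bundle on every deformation $X_A$ descends to $Y$. In particular, $(Y,\Oh_{Y,A})$ is a flat deformation of $Y$.
\end{theorem}

The two applications of Theorem \ref{main} are as follows.

\begin{corollary}\label{can}
Let $f:\X\to S$ be a smooth projective family of manifolds of general type over a scheme of finite type. Then $\Y=\Proj_S\bigoplus_m f_*K^m_{\X/S}$ is flat and projective over $S$, and its fibers are the canonical models of the fibers of $f$. All sheaves $\omega_{\Y/S}^{[m]}$ are flat over $S$, and the construction commutes with base change.
\end{corollary}

Thus passing to the canonical model defines a morphism from $S$ to the moduli stack of stable varieties.

\begin{corollary}\label{moduli}
The coarse moduli space $M_h$ of polarized non-uniruled manifolds $(X,L)$ with Hilbert polynomial $h$, with its possibly non-reduced structure, is a quasi-projective scheme.
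\end{corollary}

For semiample $K_X$ this is Viehweg's theorem \cite{Vi95}; see \cite{Ji26} for klt good minimal models. A more general statement, including non-reduced structures, was claimed in \cite{ST04} and later retracted. Koll\'ar \cite{Kol06} gave counterexamples with rational $X$ and left the non-uniruled case as a question. Quasi-projectivity does not pass from the reduction of a scheme to the scheme itself. The role of Theorem \ref{main} is to define the ample line bundle on $M_h$ itself.

The obstruction to Theorem \ref{models} is concentrated at points of codimension two of $Y$. We sweep out a neighbourhood of such a point by lines and deform the lines into $X_A$. This works as long as a line misses the bad locus, but the deformation could have a pole when the line hits it. There the line acquires a tree of rational curves in $X$. We show that these degenerate curves complete the family of lines to a proper quasi-smooth derived stack, whose trace map removes the pole. The argument is given in Section \ref{proof}.

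\section{Preparations}
\subsection{Minimal models of the fiber}
\begin{lemma}\label{mmp}
Let $X,L,m$ be as in Theorem \ref{main} and $N=mK_X+L$. There is a sequence $X=X_0\dashrightarrow\dots\dashrightarrow X_l$ of $N$-negative divisorial contractions and flips in which every $X_i$ is an adjoint model of $X$. In case (a), $K_{X_l}$ is semiample. In case (b), $H^1(X_l,\Oh(N_{X_l}))=0$.
\end{lemma}
\begin{proof}
In case (a) we run the minimal model program for $K_X$ with scaling of an ample divisor $P$. It ends with a good minimal model by \cite[\S2]{Lai11}.

In case (b), for small rational $\delta>0$ the class $(L+\delta N)/m$ is the sum of an ample divisor and a small effective one. So it is represented by a big $\Delta$ with $(X,\Delta)$ klt, and $K_X+\Delta\sim_\Q\frac{1+\delta}{m}N$. The program for $K_X+\Delta$ with scaling of $P$ terminates by \cite[Cor.~1.4.2]{BCHM10}. As $m\geq2$, the transform of $N-K_X-\Delta$ on $X_l$ is nef and big. The vanishing follows from \cite[Thm.~1-2-5]{KMM87}.

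Fix $i\geq1$ and put $Y=X_i$. The divisor $p^*N-q^*N_Y$ is effective and contains every divisor of $X$ that is contracted on $Y$. Since $L$ is nef, the negativity lemma gives $q^*L_Y\geq p^*L$. Hence $p^*K_X-q^*K_Y$ has the same two properties, and $Y$ is terminal.

The scaling number of the $i$-th step gives a rational $t>0$ such that $H_0=N/m+tP$ has nef transform on $Y$ and $p^*H_0\geq q^*\phi_*H_0$. Let $P'$ be ample on $Y$. Again by negativity, $p^*p_*q^*P'\geq q^*P'$. So $H=H_0+\varepsilon p_*q^*P'$ satisfies \eqref{adj} for small $\varepsilon>0$. The case $i=0$ is trivial.
\end{proof}

\subsection{Reduction to codimension two}
The use of depth in the next lemma goes back to Schlessinger \cite{Schl71}.

\begin{lemma}\label{codim2}
Let $Y$ be an adjoint model and $N_A$ a line bundle on $X_A$. Assume that for each point $\eta\in Y\setminus Y^\circ$ of codimension two there is a flat local morphism $\Sigma\to\Spec\Oh_{Y,\eta}$, with $\Sigma$ regular local of dimension two, such that:
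\begin{itemize}
\item[(i)] the induced map $w:\Sigma^\circ\to X$ on the punctured spectrum extends to an $A$-morphism $w_A:\Sigma^\circ\times\Spec A\to X_A$;
\item[(ii)] $w_A^*N_A$ is trivial.
\end{itemize}
Then $N_A$ descends to $Y$.
\end{lemma}
\begin{proof}
Let $A\to\bar A$ be small, $V\subset Y$ affine, and $\sigma\in N_{Y,\bar A}(V)$. The obstruction to lifting $\sigma$ to $A$ lies in
$$
H^1(V\cap Y^\circ,N)=H^2_{V\setminus Y^\circ}(V,\Oh(N_Y)).
$$
The sheaf $\Oh(N_Y)$ is Cohen--Macaulay \cite[Cor.~5.25]{KM98}, so it has no $H^2$ with support in codimension at least three. Hence this group injects into the product of the groups $H^2_\eta(\Oh(N_Y))$ over the points $\eta\in V\setminus Y^\circ$ of codimension two. By faithful flatness each factor injects into $H^1(\Sigma^\circ,w^*N)$. There our class becomes the obstruction to lifting $w_{\bar A}^*\sigma$, which by (ii) is an element of $\Oh(\Sigma)\otimes\bar A$. So it vanishes.

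The hypothesis passes to quotients of $A$. Thus a $\C$-basis of $H^0(V,\Oh(N_Y))$ lifts to $N_{Y,A}(V)$. By induction on the length, the lifts form a basis of $N_{Y,A'}(V)$ for every quotient $A'$.
\end{proof}

\subsection{Sections along the minimal model program}
\begin{lemma}\label{sections}
In the situation of Lemma \ref{mmp}, let $N_A$ be an extension of $N$ to $X_A$ that descends to all $X_i$. Then $H^0(X_A,N_A)=H^0(X_l,N_{X_l,A})$.
\end{lemma}
\begin{proof}
Sections of $N_A$ extend across closed subsets of codimension two, so flips do not change the space of sections. Suppose that $Y=X_i\to X_{i+1}$ contracts a divisor $E$, and let $\sigma$ be a section of $N_A$ on $Y^\circ\setminus E$. We have to extend $\sigma$ to $Y^\circ$.

Let $A\to\bar A$ be small. By induction on the length, the image of $\sigma$ extends to a section of $N_{Y,\bar A}$. Choose local lifts $\sigma_\alpha\in N_{Y,A}$ of this section. The differences $\sigma-\sigma_\alpha$ are local sections of $\Oh(N_Y)$ with poles along $E$, and they have the same polar parts. Suppose that the order of the pole is $d>0$, and let $r(N_Y+dE)$ be Cartier. Then their $r$-th powers restrict to a non-zero section of $\Oh_E(r(N_Y+dE))$. This is impossible, because $E$ is covered by curves on which $N_Y$ and $E$ are negative.
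\end{proof}

\subsection{Hodge theory on a good minimal model}
The following is a form of Levine's argument \cite{Le83}. It is not needed for manifolds of general type, where case (b) of Theorem \ref{main} applies with $L=0$.

\begin{lemma}\label{hodge}
Let $Y$ be an adjoint model with $K_Y$ semiample, and assume that all powers of $K_A:=K_{X_A/A}$ descend to $Y$. Then $H^0(Y^\circ,K_A^m)\to H^0(Y^\circ,K_{\bar A}^m)$ is surjective for all $m\geq2$ and all small $A\to\bar A$.
\end{lemma}
\begin{proof}
A section $\sigma$ over $\bar A$ lifts locally on $Y$, so it has an obstruction class $\ob(\sigma)\in H^1(Y,\Oh(mK_Y))$. Choose $r\geq m$ with $|rK_Y|$ free, and a general section $\psi$ of $rK_Y$ with divisor $D$. Put $c=(m-1)/r\in(0,1)$ and $Y^*=Y^\circ\setminus D$. On $Y^*$, in the analytic topology, division by $\psi^c$ identifies $m$-canonical forms with $n$-forms with values in a local system $\V$ of rank one and finite order. We claim that the composition
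\begin{equation}\label{inj}
H^1(Y,\Oh(mK_Y))\longrightarrow H^1(Y^*,\Omega^n\otimes\V)\longrightarrow H^{n+1}(Y^*,\V)
\end{equation}
is injective.

Let $\mu:W\to Y$ be a resolution that is an isomorphism over $Y^*$, with $G=W\setminus Y^*$ a simple normal crossing divisor. Let $\mathcal G$ be the sheaf of $\V$-valued $n$-forms of order at least $-1$ along each component of $G$. By the degeneration of the logarithmic Hodge spectral sequence \cite[Thm.~3.2, Rem.~3.3]{EV92}, $H^1(W,\mathcal G)$ injects into $H^{n+1}(Y^*,\V)$. Since $(Y,cD)$ is klt, we have $\Oh(mK_Y)\subset\mu_*\mathcal G$. As $c>0$, equality holds in codimension one, and hence everywhere. The claim follows from the Leray spectral sequence.

The relative de Rham complex of $Y^*_A$ with values in $\V$ resolves $\V\otimes A$, and $\V\otimes A\to\V\otimes\bar A$ splits over $\C$. Therefore the obstruction to lifting a $\V$-valued relative $n$-form from $\bar A$ to $A$ maps to zero in $H^{n+1}(Y^*,\V)$.

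By induction on the length, $\psi$ has a lift $\psi_{\bar A}$. We apply the above, with $m=r$, to the form $\psi_{\bar A}^{1/r}$. Local lifts $\psi_\alpha$ of $\psi_{\bar A}$ satisfy
$$
\psi_\alpha^{1/r}-\psi_\beta^{1/r}=\tfrac1r(\psi_\alpha-\psi_\beta)\,\psi^{-(r-1)/r}.
$$
So $\ob(\psi_{\bar A})$ lies in the kernel of \eqref{inj}, and there is a lift $\psi_A$. For the given $\sigma$ we use the form $\sigma\psi_{\bar A}^{-c}$ and its local lifts $\sigma_\alpha\psi_A^{-c}$. This shows that $\ob(\sigma)$ lies in the kernel of \eqref{inj} as well.
\end{proof}

\subsection{Traces and norms}
A morphism of derived stacks is \emph{quasi-smooth} if it is locally of finite presentation and its cotangent complex has Tor-amplitude in degrees $\geq-1$. For Deligne--Mumford stacks this means that the source is \'etale locally the derived zero locus of finitely many functions on a smooth scheme over the target. The next fact is well known; compare \cite{To12}.

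\begin{lemma}\label{trace}
Let $\pi:\mathbf C\to B$ be a proper quasi-smooth morphism from a derived Deligne--Mumford stack to a Noetherian $\C$-scheme. Then $R\pi_*\NN$ is a perfect complex for every line bundle $\NN$ on $\mathbf C$.
\end{lemma}
\begin{proof}
Locally $\NN$ is a Koszul complex on a smooth $B$-scheme. So it has bounded coherent cohomology and finite Tor-dimension over $B$. In characteristic zero $R\pi_*$ has finite cohomological dimension. Both properties therefore pass to $R\pi_*\NN$, by properness and the projection formula.
\end{proof}

Hence a function on $\mathbf C$ has a \emph{trace} in $\Oh(B)$, namely the trace of its action on $R\pi_*\Oh$. Likewise a line bundle has a \emph{norm}
$$
\Nm(\NN)=\det R\pi_*\NN\otimes(\det R\pi_*\Oh)^{-1},
$$
and a trivialization of $\NN$ trivializes its norm. Both constructions are local on $B$. Over an open set where $\pi$ is an isomorphism, they return the given function and line bundle.

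We now deduce the two corollaries. They are not used in the proofs of the theorems.

\section{Families of manifolds of general type: Simultaneous canonical models}
We prove Corollary \ref{can} together with a twisted version.

\begin{proposition}\label{simult}
Let $f:\X\to S$ be a smooth projective family of non-uniruled manifolds, with $S$ of finite type. Let either $\NN=K_{\X/S}$, with fibers of general type, or $\NN=K_{\X/S}^e\otimes\LL$, with $e\geq2$ and $\LL$ relatively ample. Put $E_k=f_*\NN^k$ and $\Y=\Proj_S\bigoplus_{k\ge0} E_k$.
\begin{itemize}
\item[(i)] $\Y$ is flat and projective over $S$ and commutes with base change.
\item[(ii)] There is an open set $\X^\circ\subset\X$ and an open immersion $\iota:\X^\circ\to\Y$ whose complement has codimension at least two in each fiber.
\item[(iii)] For all $k\in\mathbb Z$, we have $\iota_*\NN^k=\Oh_\Y(k)$, and this sheaf is flat over $S$ and commutes with base change.
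\end{itemize}
\end{proposition}
\begin{proof}
By Theorem \ref{main}, the $E_k$ are locally free and commute with base change. Stratify $S_{\rm red}$ by smooth affine varieties. Over each stratum the algebra is finitely generated by \cite{BCHM10}. So the section rings of the fibers are generated in bounded degree, and $\bigoplus E_k$ is finitely generated by Nakayama's lemma. This proves (i), and also flatness and base change for the sheaves $\Oh_\Y(k)$.

Each fiber $Y_s$ is the log canonical model of a klt pair on $X_s$. Hence $X_s\dashrightarrow Y_s$ is birational and its inverse contracts no divisor. Let $\X^\circ$ be the set of points outside the relative stable base locus at which $\X\dashrightarrow\Y$ is \'etale. By flatness, this can be tested on fibers. On each fiber the map $\X^\circ\to\Y$ is \'etale and birational, so it is an open immersion. This gives (ii).

Finally, $\Oh_\Y(k)$ is flat, has divisorial sheaves as fibers, and agrees with $\NN^k$ on $\X^\circ$. So it equals $\iota_*\NN^k$ by \cite[Prop.~3.5]{HK04}.
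\end{proof}

\section{The moduli scheme of polarized non-uniruled manifolds}
As in \cite{Vi95,Kol06}, a polarization is an isomorphism class of ample line bundles; in a family it is taken up to pull-backs from the base. By Matsusaka's big theorem, \cite{MM64} and \cite{KeM97}, the space $M_h$ is a separated algebraic space of finite type. We treat its connected components one at a time.

Choose $\nu$ such that $\nu L$ is very ample and has no higher cohomology for all $(X,L)$. Put $r=h(\nu)$ and fix an integer $e>(\nu L)^n$. We apply Proposition \ref{simult} to $\NN=K^e_{\X/S}\otimes\LL^\nu$ and write $r_k$ for the rank of $E_k$. Following Viehweg, we consider
$$
\lambda=(\det E_k)^{r}\otimes(\det f_*\LL^\nu)^{-kr_k}.
$$
This bundle is unchanged if $\LL$ is twisted from the base, and by Theorem \ref{main} it is compatible with every base change. So a power of it descends to $M_h$. We show that it is ample for sufficiently divisible $k$. For this we add a small multiple of a polarizing divisor, as in \cite{KX20}.

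\begin{proof}[Proof of Corollary \ref{moduli}]
We use that the stable pairs $(Y,\frac1eD)$ of given dimension and volume have a projective coarse moduli space $SP$ \cite[Thm.~8.2]{Kol23}. For sufficiently divisible $k$, a power of the determinant of the direct image of $k(eK+D)$ descends to an ample bundle on $SP$ \cite[Thm.~1.1 and \S1.1]{KP17}.

Let $(\X,\LL)$ be a family over a reduced base $S$. Let $P\to S$ be the bundle of lines in $f_*\LL^\nu$, with universal divisor $\DD$, and let $\DD_\Y$ be the closure of $\DD\cap\X^\circ_P$ in $\Y_P$. Every $D\in|\nu L|$ has multiplicities at most $(\nu L)^n<e$, so $(X,\frac1eD)$ is klt. Its log canonical model is the corresponding fiber of $(\Y_P,\frac1e\DD_\Y)\to P$. By Proposition \ref{simult},
$$
\Oh\big(k(eK_{\Y_P/P}+\DD_\Y)\big)=\Oh_\Y(k)\otimes\Oh_P(k),
$$
which is invertible and relatively ample. So this is a stable family \cite[4.7]{Kol23}, and it defines a map $P\to SP$. For a suitable projective embedding of $SP$, the hyperplane bundle pulls back to $(\det E_k)^a\otimes\Oh_P(d)$, where $a>0$ and $d=akr_k$.

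The fibers of $P$ have dimension $r-1$. Thus $r$ linear forms $t_1,\dots,t_r$ on $SP$ have a fiberwise resultant $\Res(t_1,\dots,t_r)$, which is a section of
$$
(\det E_k)^{ard^{r-1}}\otimes(\det f_*\LL^\nu)^{-d^r}=\lambda^{ad^{r-1}}.
$$
These sections are functorial in $S$ and have no common zero. They define a map $c$ from $(M_h)_{\rm red}$ to a projective space. The point $c(X,L)$ determines the image of $|\nu L|$ in $SP$. Indeed, a point lies in this image if and only if the resultant vanishes for all $t_1,\dots,t_r$ vanishing at that point.

Suppose that $c(X,L)=c(X',L')$. Then for every $D\in|\nu L|$ there are $D'\in|\nu L'|$ and an isomorphism $g:(Y,D_Y)\to(Y',D'_{Y'})$. Each such $g$ respects the ample bundles $\Oh(k)$. There are only finitely many of them, since no linear algebraic group of positive dimension acts faithfully on a non-uniruled variety. The divisors $D$ for which a given $g$ works form a linear subspace of $|\nu L|$. So one $g$ works for all $D$. It identifies the two linear systems on $Y$ and $Y'$, and hence their images $X$ and $X'$ in $\PP^{r-1}$. Thus $(X,\nu L)\cong(X',\nu L')$, and $c$ has finite fibers.

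By Zariski's main theorem, $c$ is quasi-affine. So $(M_h)_{\rm red}$ is a scheme on which $\lambda$ is ample. Being a scheme, and ampleness of a given line bundle, are unaffected by nilpotents. Hence $M_h$ is quasi-projective.
\end{proof}

\section{Deformation of adjoint models}\label{proof}
We fix $X$, $Y$, $H$, $X_A$ and $N_A$ as in Theorem \ref{models}, and a point $\eta\in Y\setminus Y^\circ$ of codimension two. Our aim is to verify the hypothesis of Lemma \ref{codim2}.

\subsection{Setup}
Being terminal, $Y$ is smooth at $\eta$. Choose $a>0$ such that $aH$ is integral and $aH_Y$ is very ample. General sections $z_0,\dots,z_n$ of $aH_Y$ define a finite map $z:Y\to\PP^n$ that is \'etale at $\eta$, with $z(\eta)\in\Af^n=\{z_0\neq0\}$. By \eqref{adj}, the $z_i$ are also sections of $aH$ on $X$.

Let $T$ be the space of pairs of distinct points $b_0,b_1\in\Af^n$. It carries the family of parametrized lines
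$$
\ell:\PP^1\times T\to\PP^n,\qquad \ell(\zeta,b_0,b_1)=(1-\zeta)b_0+\zeta b_1 .
$$
Over $\Af^n$ this map is smooth with irreducible fibers. So the preimage of the closure of $z(\eta)$ in $\Af^1\times T$ is irreducible of codimension two. It maps generically finitely to a prime divisor in $T$. Let $R$ be the strict henselization of the local ring of this divisor. It is a discrete valuation ring, with fraction field $F$ and algebraically closed residue field $k$.

Let $y\in\Af^1(k)$ lie over the generic point of the above preimage; then $y\neq0,1$. Let $\Sigma$ be the henselization of $\PP^1_R$ at $y$. Since $z$ is \'etale at $\eta$, the map $\ell$ lifts to a flat local morphism $\Sigma\to\Spec\Oh_{Y,\eta}$. We obtain
$$
w:\Sigma^\circ\to Y^\circ\subset X,\qquad z\circ w=\ell .
$$
The lines meeting the closure of $z(\eta)$ cover $\PP^n$. Hence $w$ sends the generic point of the closed fiber $\Sigma_k$ to the generic point of $X$. The restriction of $w$ to $\Sigma_k\setminus\{y\}$ extends to a map $w_0:\Sigma_k\to X$. Put $x=w_0(y)$. We have $x\notin Y^\circ$, since the limit in $Y$ is $\eta$.

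We use the valuative criterion for stable maps \cite[\S4.2]{FP97} locally on the curve. After a finite extension $R'$ of $R$, resolution of indeterminacies and semistable reduction replace $y$ by a tree of rational curves over which $w$ extends. We contract the unstable components of this tree. Such a \emph{stable extension} is unique: it is the relative $\Proj$ of the powers of $\omega\otimes w^*\Oh_X(3)$, with $\Oh_X(1)$ ample. As usual, uniqueness also holds for families with nodal generic fiber, by treating the components separately. Let $\gamma\in N_1(X)$ be the class of the tree. If $\gamma=0$, the tree is empty.

\subsection{An auxiliary target}
The lines $\ell$ lift to $X$ only near $y$. To treat them as compact curves, we glue $X$ to $\PP^n$.

Since $X$ is not uniruled, there is a dense affine open set $U\subset Y^\circ$ that meets no rational curve in $X$ of $(H-K_X)$-degree at most $(H-K_X)\cdot\gamma$. This remains true over every extension of $\C$. After shrinking $U$, the map $z:U\to\Af^n$ is defined and \'etale, and $N_A$ is trivial on $U_A$. As $U$ is affine, $z$ extends to an \'etale map $U_A\to\Af^n_A$.

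Let $\tilde U=U_A\sqcup\PP^n_A$. The union of the diagonal and $\tilde U\times_{\PP^n_A}\tilde U$ is an \'etale equivalence relation on $X_A\sqcup\PP^n_A$. Its quotient $X'_A$ is a quasi-separated algebraic space, smooth and of finite type over $A$. In general it is not separated. It contains $\PP^n_A$ as an open subspace, and there is an \'etale map
$$
\tau:X_A\to X'_A .
$$
Modulo the maximal ideal of $A$, the map $\tau:X\to X'$ equals $z$ on $U$ and identifies $B:=X\setminus U$ with $X'\setminus\PP^n$.

The bundles $N_A$ and $\Oh_{\PP^n_A}$ glue to a line bundle $\NN$ on $X_A'$. The bundles $\Oh_X(aH)$ and $\Oh_{\PP^n}(1)$ glue to a line bundle $\HH$ on $X'$, with global sections $z_0,\dots,z_n$.

The closed set $Q=w^{-1}(B)\cup\{y\}\subset\Sigma$ meets $\Sigma_k$ only in $y$. Since $R$ is henselian, $Q$ is finite over $R$. It maps isomorphically to a closed subset of $\PP^1_R$ whose preimage in $\Sigma$ is $Q$. So $\ell$ on $\PP^1_R\setminus Q$ and $\tau\circ w$ on $\Sigma^\circ$ glue to a map
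$$
v:\PP^1_R\setminus\{y\}\to X'.
$$
Let $v_F$ be its generic fiber. Let $v_0:\PP^1_k\to X'$ be its closed fiber, extended across $y$ by $\tau\circ w_0$. Then $v_0^{-1}(B)=\{y\}$.

Along the image of $v_F$, the sections $z_i$ define an \'etale map to $\PP^n$ that takes $v_F$ to $\ell$. Therefore
\begin{equation}\label{generic}
v_F^*\HH=\Oh(1),\qquad v_F^*T_{X'}=\ell^*T_{\PP^n}=\Oh(2)\oplus\Oh(1)^{n-1}.
\end{equation}

\subsection{The moduli stack}
Let $\mathfrak P$ be the smooth stack of nodal curves $C$ of genus zero with three marked points $0,1,\infty$ on one component, called the \emph{main component}. Stabilization contracts $C$ onto the main component, which is thereby identified with $\PP^1$.

Consider the derived stack of pairs $(C,u)$, where $C\in\mathfrak P$ and $u:C\to X'_A$ satisfies
$$
(u(0),u(1))\in T_A,\qquad u(\infty)\in\{z_0=0\}\subset\PP^n_A .
$$
Let $\Mall$ be its base change from $T_A$ to $R\otimes A$. The underlying classical stack is algebraic, quasi-separated and locally of finite type by \cite[Thm.~1.2]{HR19}, which allows non-separated targets. For the derived structure see \cite[Thm.~2.2.6.11]{TV08}, and \cite{STV15} for the case of stable maps.

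The tangent complex of $\Mall$ relative to $\mathfrak P\times\Spec (R\otimes A)$ is $R\Gamma(C,\mathcal T)$. Here $\mathcal T\subset u^*T_{X'}$ consists of the sections that vanish at $0$ and $1$ and are tangent to $\{z_0=0\}$ at $\infty$. This complex lives in degrees $0$ and $1$, so $\Mall$ is quasi-smooth over $R\otimes A$. This is the step that depends on the smoothness of $X$.

Let $\xi\in\Mall(F)$ be the point $v_F$. At $\xi$ we have $\mathcal T=\Oh(-1)^n$ by \eqref{generic}, so $\Mall$ is \'etale over $R\otimes A$ there.

Given a one-pointed stable map of genus zero to $X_k$, of class $\gamma$ and with marked point going to $x$, we can attach it to $v_0$ at $y$. Let $\KK$ be the set of points in the closed fiber of $\Mall$ obtained in this way. If $\gamma=0$, we put $\KK=\{v_0\}$. The set $\KK$ is the image of a proper $k$-stack, and it contains the limit of $\xi$ given by the stable extension. All its members therefore have the same total degrees as $\xi$:
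\begin{equation}\label{total}
\deg u^*\HH=1,\qquad \deg u^*T_{X'}=n+1 .
\end{equation}

\subsection{Main part of the argument}
\begin{lemma}\label{generization}
Let $O$ be a complete discrete valuation ring with algebraically closed residue field. Let $(C,u)$ be an $O$-point of $\Mall$ with closed fiber in $\KK$. If $R\to O$ is injective, the generic fiber is $\xi$. Otherwise it lies in $\KK$.
\end{lemma}
\begin{proof}
After a finite extension, the components and nodes of the generic fiber are defined over the fraction field $F'$ of $O$. Write this fiber as $C_1\cup\Gamma$, where $C_1=\PP^1_{F'}$ is the main component, and put $u_1=u|_{C_1}$.

\emph{Step 1: Lifting to $X$.} Let $\Sigma_O$ be the henselization of $\PP^1_O$ at $y$, and put $C_\Sigma=C\times_{\PP^1_O}\Sigma_O$. This scheme is proper over $\Sigma_O$. Its closed fiber maps into $B$, over which the \'etale map $\tau$ is an isomorphism. By proper base change for sections of \'etale sheaves, $u$ has a unique lift $\tilde u:C_\Sigma\to X$.

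The curve $\Gamma$ specializes into the tree over $y$, so it lies in $C_\Sigma$. Through $\tilde u$ it has a class in $N_1(X)$, and $\gamma-[\Gamma]$ is effective. Each connected component of $\Gamma$ specializes to a subtree that contains a leaf, so by stability it is not contracted by $\tilde u$. From \eqref{total} we get
\begin{equation}\label{degrees}
\deg u_1^*\HH=1-aH\cdot\Gamma,\qquad \deg u_1^*T_{X'}=n+1+K_X\cdot\Gamma .
\end{equation}

\emph{Step 2: The rational map $[z_0:\dots:z_n]\circ u_1$ equals $\ell$.} Suppose first that $K_X\cdot\Gamma\geq0$. Then $H\cdot\Gamma\geq0$ by \eqref{adj}, so the rational map has degree at most one by \eqref{degrees}. The conditions at $0,1,\infty$ force it to be $\ell$.

Now suppose that $K_X\cdot\Gamma<0$. Write $u_1^*T_{X'}=\bigoplus\Oh(d_i)$. Then $\sum d_i\leq n$ by \eqref{degrees}, and some $d_i$ is at least $2$ because $u_1$ is not constant. Differentiating $u_1$ along a $\C$-derivation $\partial$ of $F'$ gives a section $\partial u_1$ of $u_1^*T_{X'}$. Its values at $0$ and $1$ are $\partial b_0$ and $\partial b_1$. The $2n$ coordinates of $b_0,b_1$ in $F'$ have transcendence degree $2n$ over $\C$ if $R\to O$ is injective, and $2n-1$ otherwise. So the evaluation map
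$$
H^0(C_1,u_1^*T_{X'})\to T_{b_0}\Af^n\oplus T_{b_1}\Af^n
$$
has corank zero in the first case and at most one in the second. A summand $\Oh(d)$ contributes $0$, $1$ or $2$ to the corank, according as $d>0$, $d=0$ or $d<0$. It follows that
$$
u_1^*T_{X'}=\Oh(2)\oplus\Oh(1)^{n-2}\oplus\Oh ,
$$
and that $R\to O$ factors through $k$.

Let $\partial$ now be a $k$-derivation of $F'$. Then $\partial u_1$ vanishes at $0$ and $1$. By the splitting above, it is a constant multiple of $du_1(\zeta(\zeta-1)\partial_\zeta)$. The latter is transverse to $\{z_0=0\}$ at $\infty$, because this holds on the closed fiber, whereas $\partial u_1$ is tangent to it. Hence $\partial u_1=0$. So the rational functions $u_1^*(z_i/z_0)$ are killed by all $k$-derivations of $F'$, and they lie in $k(\zeta)$. They are therefore equal to their specializations on the closed fiber, which are the coordinates of $\ell$.

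\emph{Step 3: The main component.} Consider the open subset of $\Sigma_O$ on which $\tilde u$ and the pull-back of $w$ are both defined and take values in $U$. It is irreducible and contains the generic point of the closed fiber. The two maps agree at that point, by uniqueness of the lift of $v_0$. By Step 2, both lift $\ell$ through the separated \'etale map $z:U\to\Af^n$. So they coincide, and
\begin{equation}\label{lift}
\tilde u=w\quad\text{as rational maps }\Sigma_O\dashrightarrow X .
\end{equation}
As $X$ is separated, this determines $u_1$ near all points that specialize to $y$. At the other points, $u_1$ takes values in the open subspace $\PP^n$ and equals $\ell$. Thus $u_1$ is the base change of $v_F$ if $R\to O$ is injective, and of $v_0$ otherwise.

\emph{Step 4: The other components.} If $u_1=v_F$, then \eqref{generic} and \eqref{degrees} give $H\cdot\Gamma=K_X\cdot\Gamma=0$. Since $H-K_X$ is ample, $\Gamma$ is empty and the generic fiber is $\xi$.

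If $u_1=v_0$, then by \eqref{lift} the map $\tilde u$ factors through $w_0$ on the closure of $C_1$ in $C_\Sigma$. So the components of the special tree that lie in this closure are contracted, and $[\Gamma]=\gamma$. By the choice of $U$, each connected component of $\Gamma$ maps into $B$. It is therefore attached at $v_0^{-1}(B)=\{y\}$. Stability is an open condition, so the generic fiber lies in $\KK$.
\end{proof}

\begin{proposition}\label{proper}
The set $\KK\cup\{\xi\}$ is open in $\Mall$. The open substack $\M$ that it defines is a derived Deligne--Mumford stack, proper and quasi-smooth over $R\otimes A$. Its generic fiber is $\Spec(F\otimes A)$.
\end{proposition}
\begin{proof}
The set is constructible, and it is stable under generization by Lemma \ref{generization}. So it is open. It is quasi-compact, and its points have finite automorphism groups by stability. The generic fiber is \'etale over $F\otimes A$ and consists of one $F$-rational point without automorphisms. So it is $\Spec(F\otimes A)$.

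For separatedness it suffices to consider two $O$-points as in Lemma \ref{generization} and an isomorphism of their generic fibers. This isomorphism respects the lifts $\tilde u$. On the main component this follows from \eqref{lift}, and on $\Gamma$ it holds because $\Gamma$ maps into $B$. By uniqueness of stable extensions of maps to the projective variety $X$, it extends uniquely over $\Sigma_O$. Away from the points that specialize to $y$, both families are $(\PP^1_O,\ell)$. So the isomorphism extends over $O$.

Finally, $\M$ is covered by the images of a proper $k$-stack and of the stable extension over $\Spec R'$. Hence it is proper.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{models}]
Let $\mathbf u:\mathbf C\to X'_A$ be the universal map over $\M$. Stabilization gives a proper morphism
$$
\pi:\mathbf C\to\PP^1_{R\otimes A}.
$$
Its source is quasi-smooth and its target is smooth over $R\otimes A$, so $\pi$ is quasi-smooth. By Proposition \ref{proper}, it is an isomorphism over $\PP^1_{F\otimes A}$. There $\mathbf u$ is a deformation of $v_F$.

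Put $\Omega=\Af^1_R\setminus Q$. The map $\mathbf u$ sends $\pi^{-1}(\Omega_A)$ into the open subspace $\Af^n_A\subset X'_A$, as one sees on the members of $\KK$ and on $\xi$. By Lemma \ref{trace}, the traces of its $n$ coordinates define a map $\Omega_A\to\Af^n_A$. This map agrees with $\mathbf u$ over $F\otimes A$. The two glue to an $A$-morphism
$$
v_A:(\Omega\cup\PP^1_F)\times\Spec A\to X'_A .
$$
It reduces to $v$ on $\PP^1_F$, and hence also on $\Omega$.

The line bundle $\Nm(\mathbf u^*\NN)$ is defined on all of $\PP^1_{R\otimes A}$. Over $F\otimes A$ it equals $v_A^*\NN$. Over $\Omega_A$, the trivialization of $\NN$ on $\Af^n_A$ trivializes both bundles, compatibly with this equality. So $v_A^*\NN$ extends across $y$.

The scheme $\Sigma^\circ$ maps into $\Omega\cup\PP^1_F$, and on it $v=\tau\circ w$. Since $\tau$ is \'etale, $v_A$ lifts to a map $w_A:\Sigma^\circ\times\Spec A\to X_A$ that extends $w$. The bundle $w_A^*N_A=v_A^*\NN$ extends to the local scheme $\Sigma\times\Spec A$, so it is trivial. Now Lemma \ref{codim2} applies.
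\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be an Artin quotient of $\Oh_{S,s}$, and let $N_A$ be the restriction of $K^m_{\X/S}\otimes\LL$ to $X_A$. In the analytic case, $X_A$ and $N_A$ are algebraic by GAGA and induction on the length. By the theorem on formal functions and the base change theorem (see \cite[Ch.~III]{BS76} for complex spaces), it suffices to show that
$$
H^0(X_A,N_A)\to H^0(X_{\bar A},N_{\bar A})
$$
is surjective for every small $A\to\bar A$. For $m=1$ this is \cite[Thm.~5.5]{De68}, so let $m\geq2$.

In both cases $X$ is not uniruled. Take the sequence of Lemma \ref{mmp} and put $Y=X_l$. By Theorem \ref{models}, all line bundles on $X_A$ descend to all $X_i$. By Lemma \ref{sections}, the map above is the map on global sections induced by the surjection in
$$
0\to\Oh_Y(N_Y)\to N_{Y,A}\to N_{Y,\bar A}\to0 .
$$
In case (b) it is surjective because $H^1(Y,\Oh_Y(N_Y))=0$. In case (a) it is surjective by Lemma \ref{hodge}.
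\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[BS76]{BS76} C.~B\u{a}nic\u{a}, O.~St\u{a}n\u{a}\c{s}il\u{a}, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.
\bibitem[Be09]{Be09} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[CP20]{CP20} J.~Cao, M.~P\u{a}un, \emph{On extension of pluricanonical forms defined on the central fiber of a K\"ahler family}, arXiv:2012.05063.
\bibitem[Ca89]{Ca89} F.~Catanese, \emph{Everywhere non reduced moduli spaces}, Invent. Math. 98 (1989).
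\bibitem[De68]{De68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).
\bibitem[EV92]{EV92} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem[FP97]{FP97} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).
\bibitem[HR19]{HR19} J.~Hall, D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem[HK04]{HK04} B.~Hassett, S.~Kov\'acs, \emph{Reflexive pull-backs and base extension}, J. Algebraic Geom. 13 (2004).
\bibitem[Ji26]{Ji26} X.~Jiang, \emph{Quasi-projective moduli for polarized klt good minimal models}, arXiv:2605.09898.
\bibitem[Ka99]{Ka99} Y.~Kawamata, \emph{Deformations of canonical singularities}, J. Amer. Math. Soc. 12 (1999).
\bibitem[KMM87]{KMM87} Y.~Kawamata, K.~Matsuda, K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).
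\bibitem[KeM97]{KeM97} S.~Keel, S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).
\bibitem[Kol06]{Kol06} J.~Koll\'ar, \emph{Non-quasi-projective moduli spaces}, Ann. of Math. 164 (2006).
\bibitem[Kol21]{Kol21} J.~Koll\'ar, \emph{Deformations of varieties of general type}, arXiv:2101.10986.
\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KM92]{KM92} J.~Koll\'ar, S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. 5 (1992).
\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KX20]{KX20} J.~Koll\'ar, C.~Xu, \emph{Moduli of polarized Calabi--Yau pairs}, Acta Math. Sin. (Engl. Ser.) 36 (2020).
\bibitem[KP17]{KP17} S.~Kov\'acs, Z.~Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. 30 (2017).
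\bibitem[Lai11]{Lai11} C.-J.~Lai, \emph{Varieties fibered by good minimal models}, Math. Ann. 350 (2011).
\bibitem[Le83]{Le83} M.~Levine, \emph{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. 74 (1983).
\bibitem[MM64]{MM64} T.~Matsusaka, D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).
\bibitem[Na20]{Na20} P.~Naumann, \emph{Positivity of direct images with a Poincar\'e type twist}, arXiv preprint, 2020.
\bibitem[Pa07]{Pa07} M.~P\u{a}un, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007).
\bibitem[Schl71]{Schl71} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).
\bibitem[Sch12]{Sch12} G.~Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).
\bibitem[ST04]{ST04} G.~Schumacher, H.~Tsuji, \emph{Quasi-projectivity of moduli spaces of polarized varieties}, Ann. of Math. 159 (2004); retraction, ibid. 198 (2023), 1305.
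\bibitem[STV15]{STV15} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem[Siu98]{Siu98} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[Siu02]{Siu02} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.
\bibitem[To12]{To12} B.~To\"en, \emph{Proper local complete intersection morphisms preserve perfect complexes}, arXiv:1210.2827.
\bibitem[TV08]{TV08} B.~To\"en, G.~Vezzosi, \emph{Homotopical algebraic geometry II}, Mem. Amer. Math. Soc. 193 (2008).
\bibitem[Vi95]{Vi95} E.~Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.
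\end{thebibliography}

\end{document}
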